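\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\mathfrak p}
\newcommand{\hG}{\widehat G}
\newcommand{\hu}{\widehat u}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\wt}{wt}

\title{On the coalescence of ground states for a continuous-time directed polymer in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
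We consider a directed polymer at zero temperature in a marked Poisson environment on $\R\times\R^d$. For $d=1$, semi-infinite ground states with a common velocity are known to coalesce, by arguments that rest on planarity. We prove that they coalesce in every dimension. It follows that the associated randomly forced Hamilton--Jacobi equation has exactly one stationary solution for each slope, which attracts all data with that slope. For this forcing, this proves the one force--one solution principle conjectured by Bakhtin and Khanin.
\end{abstract}

\maketitle

\section{Introduction}

This article constructs the infinite volume limit of a continuous-time directed polymer at zero temperature, in any space dimension. Much is known about polymers in weak disorder. For instance, Fukushima and Junk~\cite{FJ} identified the endpoint rate function of a lattice model near the origin. They note that the convexity of this function is a main difficulty in strong disorder, and that a symmetry removes this difficulty for the Poissonian model of~\cite{CY}. Even with that symmetry, the basic question of whether a long polymer forgets its boundary condition has been answered in strong disorder only for $d=1$. Our aim is to answer it for ground states in all dimensions.

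Let $\omega$ be a Poisson point process on $\R\times\R^d$ with Lebesgue intensity. Each $z\in\omega$ carries an independent mark $M_z$ with density $\rho=e^{-U}$ on $(0,\infty)$. We assume that $U$ is convex and that $cy^2\le U(y)\le y^C$ for large $y$. The absolute value of a Gaussian variable is an example. Here and below, $c$ and $C$ are positive constants that depend only on $d$ and $\rho$ unless indicated, and that may change from line to line. For an absolutely continuous path $\gamma\colon[s,t]\to\R^d$, the Hamiltonian is
\[
H(\gamma)=\sum_{r\in[s,t):\,(r,\gamma(r))\in\omega}M_{(r,\gamma(r))}-\frac12\int_s^t|\dot\gamma(r)|^2\,dr .
\]
For $p=(s,x)$ and $q=(t,y)$ with $s<t$, let $G(p,q)$ be the supremum of $H$ over paths from $p$ to $q$. A maximizer is a ground state of the polymer, and we call it a \emph{geodesic}. We have $G(p,q)+G(q,z)\le G(p,z)$, with equality if $q$ lies on a geodesic from $p$ to $z$. A \emph{ray} is a path on $[s,\infty)$ whose finite pieces are geodesics. It has \emph{velocity} $v$ if $\gamma(t)/t\to v$. Two rays \emph{coalesce} if they agree from some time on.

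The model also has a meaning as a stochastic partial differential equation. Given a datum $F$ at time $t$, the function
\begin{equation}\label{eq:HJ}
\varphi(p)=\sup_y\{G(p,(t,y))+F(y)\}
\end{equation}
is the variational solution of the Hamilton--Jacobi equation with Hamiltonian $\frac12|\nabla\varphi|^2$, forced by $\omega$ and run backward in time. Up to sign, its gradient solves the inviscid Burgers equation. We call $\varphi\colon\R\times\R^d\to\R$ a \emph{global solution} if \eqref{eq:HJ} holds with $F=\varphi(t,\cdot)$ for every $t$. A random global solution is \emph{stationary with slope $v$} if $\varphi(t,\cdot)-\varphi(t,0)$ is locally bounded, equals $v\cdot y+o(|y|)$ as $|y|\to\infty$, and has a law that does not depend on $t$.

We first collect the standard properties of the model. Proofs are in the appendix.

\begin{thmx}\label{thm:known}
\begin{enumerate}
\item[(i)] Almost surely, geodesics exist between all pairs of points and are piecewise linear with corners in $\omega$. The geodesic is unique if each endpoint is either deterministic or in $\omega$.
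\item[(ii)] We have $\p:=\lim_{t\to\infty}\E[G((0,0),(t,0))]/t\in(0,\infty)$. The field
\[
\hG(p,q):=G(p,q)-\p(t-s)+\frac{|y-x|^2}{2(t-s)}\ \ge\ -\p(t-s)
\]
is covariant under translations and under the shears $(r,x)\mapsto(r,x+rv)$, all of which preserve the law of $\omega$. In particular $\hG(p,q)$ has the law of $\hG_{t-s}:=\hG((0,0),(t-s,0))$.
\item[(iii)] For $t\ge1$ and $0\le\lambda\le c$ we have $\E[e^{\lambda\hG_t}]\le e^{C\lambda^2t}$. The sum $\Sigma_t$ of the marks on the geodesic from $(0,0)$ to $(t,0)$ satisfies $\E[e^{\Sigma_t}]\le e^{Ct}$.
\end{enumerate}
\end{thmx}

The closest earlier result is due to Bakhtin, Cator and Khanin, who introduced the model with constant marks.

\begin{thmx}[\cite{BCK}]
Let $d=1$, let all marks equal one, and fix $v\in\R$. Almost surely, there is a ray with velocity $v$ from every point, and any two such rays coalesce.
\end{thmx}

Our main result removes the restriction on the dimension.

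\begin{theorem}\label{thm:main}
Let $d\ge1$ and $v\in\R^d$. Then the following hold almost surely.
\begin{enumerate}
\item[(i)] There is a ray with velocity $v$ from every point, and any two rays with velocity $v$ coalesce. From a point of $\omega$ there is only one such ray.
\item[(ii)] There is a function $\cB_v$ such that, for every compact $K\subset\R\times\R^d$,
\[
G(p,(t,y))-G(q,(t,y))=\cB_v(p,q)\q\text{ for all }p,q\in K
\]
as soon as $t$ is large enough and $|y/t-v|$ is small enough.
\item[(iii)] Suppose that $t_k\to\infty$ and that $\sup_y\{|F_k(y)-v\cdot y|-\eps|y|\}\le o(t_k)$ for every $\eps>0$. Let $\varphi_k$ be the solution \eqref{eq:HJ} with datum $F_k$ at time $t_k$. On every compact set, $\varphi_k(p)-\varphi_k(q)=\cB_v(p,q)$ for all large $k$.
\end{enumerate}
Moreover, $\cB_v(\cdot,0)$ is a stationary global solution with slope $v$, and it is the only one up to an additive constant.
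\end{theorem}

Part (iii) and the last sentence form the \emph{one force--one solution principle}. It was proved on the circle in~\cite{EKMS} and on tori in~\cite{IK}. On the line it was proved in~\cite{BCK,Bak} and, at positive temperature, in~\cite{BL}. For weak disorder in $d\ge3$, see~\cite{Kif}. Bakhtin and Khanin~\cite{BK} conjectured that it holds on $\R^d$ for every $d$. To our knowledge, no case of this conjecture in strong disorder was known for $d\ge2$.

The proofs of coalescence for $d=1$ go back to Licea and Newman~\cite{LN} and use the fact that paths in the plane are ordered. What can be said about first-passage geodesics without planarity is described in~\cite{HN,Ale23}, where coalescence is left open in higher dimensions. The recent advances~\cite{OAI,JRS} also concern planar models. Note that for large $d$ two \emph{independent} paths would not meet, so the coalescence in Theorem~\ref{thm:main} is caused entirely by the disorder.

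Our proof has three parts. In Section~\ref{sec:main} we show that a rare, very good stretch of environment attracts all long geodesics. By the BK inequality it usually has no room for two disjoint ones, so the geodesics meet. This requires infinitely many scales at which the cost of reaching such a stretch is comparable to the gain it can offer. We find these scales in Section~\ref{sec:scales}, using a power lower bound on the fluctuations. The published lower bounds for non-solvable models do not suffice (see~\cite{BC} and the open problems in~\cite{Cha}), so we prove the one we need in Section~\ref{sec:var}.

\begin{remark}
Several ingredients are adapted from earlier work. The straightness argument is Newman's~\cite{New}. The BK inequality is used against disjoint geodesics in~\cite{BHS}. Lower bounds on passage times are deduced from upper tail estimates in~\cite{Ale97}, and record scales of the fluctuations are used in~\cite{BSS}. Section~\ref{sec:var} compares a law with perturbations of it, as in~\cite{Cha,BC}. The idea of exploiting the freedom to choose \emph{when} an exceptional gain occurs was suggested by~\cite{JL}.
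\end{remark}

\section{Proof of the main result}\label{sec:main}

By applying a shear, we may assume $v=0$. We use the following form of the BK inequality. It is proved in~\cite{vdB} for bounded regions and extends by monotone convergence.

\begin{thmx}[\cite{vdB}]\label{thm:BK}
Let $\mathcal F$ be a measurable family of finite sets of marked points. Then
\[
\P(\omega\text{ contains two disjoint members of }\mathcal F)\le\P(\omega\text{ contains a member of }\mathcal F)^2 .
\]
\end{thmx}

The \emph{cells} at scale $(t,\sigma)$ are the cubes $\square_i=\sqrt{t\sigma}\,(i+[0,1)^d)$, $i\in\Z^d$. Note that $|x|^2\ge t\sigma(|i|^2/2-d)$ on $\square_i$. We put
\[
X_{t,\sigma}=\sup_{x,y\in\square_0}\hG((0,x),(t,y)).
\]
By Theorem~\ref{thm:known}(ii), the corresponding supremum over any pair of cells, in any time slab of length $t$, has the same law. The next proposition contains all the estimates we need. It is proved in Section~\ref{sec:scales}.

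\begin{proposition}\label{prop:input}
There is a non-decreasing function $\hu$ on $[1,\infty)$ with $1\le\hu(t)\le Ct^{2/3}$ and the following properties.
\begin{enumerate}
\item[(i)] If $\sigma\ge\hu(t)$, then $\P(X_{t,\sigma}>g)\le Ce^{-g/\sigma}$ for all $g$.
\item[(ii)] If $\sigma\ge\hu(t)$, $\eps\in(0,1]$ and $A,b\ge1$, then
\[
\P\Big(|\hG((0,x),(t,y))|>A\sigma+\eps\,\frac{|x|^2+|y|^2}t\text{ for some }x,y\Big)\le C_b\,\eps^{-d}A^{-b}.
\]
\item[(iii)] There are pairs $(\ell,\sigma_0)$, with both entries arbitrarily large, such that $\P(\hG_\ell\ge\sigma_0)\ge c$ and $\hu(t)\le C\sigma_0(t/\ell)^{3/4}$ for all $t\ge\ell$.
\end{enumerate}
\end{proposition}

Suppose that a geodesic passes through $p,q,z$ in this order, taking times $\tau,\tau'$ and having mean velocities $w,w'$ on the two pieces. Then
\begin{equation}\label{eq:three}
\frac{\tau\tau'}{2(\tau+\tau')}|w-w'|^2=\hG(p,q)+\hG(q,z)-\hG(p,z).
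\end{equation}
We combine this identity with the following two lemmas.

\begin{lemma}\label{lem:shape}
Almost surely, for every $\eps>0$ and all large $t$,
\[
|\hG((s,x),(s',y))|\le\eps t+\eps(|x|^2+|y|^2)/t\quad\text{ whenever }s,s'\in[-t,t]\text{ and }s'-s\ge t/10 .
\]
\end{lemma}

\begin{proof}
For integer times, with $t/20$ in place of $t/10$, use Proposition~\ref{prop:input}(ii) with $A=t^{1/10}$, a union bound and the Borel--Cantelli lemma. Since a path may rest, $G((s,x),(s',y))$ is monotone in $s$ and in $s'$. Rounding the times changes the other terms of $\hG$ by $O(1+(|x|^2+|y|^2)/t^2)$.
\end{proof}

Let $L,\sigma\ge1$ satisfy $\hu(t)\le\sigma(t/L)^{3/4}$ for $t\ge L$, and write $t_k=2^kL$. Let $\mathcal S(A)$ be the event that
\[
|\hG((t_k,x),(t_j,y))|\le A\sigma2^{4k/5}+\eps2^{-k/5}\,\frac{|x|^2+|y|^2}{t_k}
\]
for all $k\ge1$, $j\in\{k+1,k+2\}$ and $x,y\in\R^d$. For fixed $\eps$, Proposition~\ref{prop:input}(ii) with $b=4d+20$ shows that $\P(\mathcal S(A))\to1$ as $A\to\infty$, uniformly in $L$ and $\sigma$.

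\begin{lemma}\label{lem:straight}
Let $\eps$ be small enough and suppose that $\mathcal S(A)$ holds. Let $1\le k<k'$, let $\gamma$ be a geodesic on $[t_k,t_{k'}]$, and put $v_j=(\gamma(t_{j+1})-\gamma(t_j))/t_j$. Then
\[
\max_{k\le j<k'}|v_j|\le C2^{-k/10}\Big(\sqrt{A\sigma/L}+\sqrt\eps\,\frac{|\gamma(t_k)|}{t_k}\Big)+4\,\frac{|\gamma(t_{k'})-\gamma(t_k)|}{t_{k'}},
\]
where $C$ does not depend on $\eps$.
\end{lemma}

\begin{proof}
Call the left-hand side $V$. We have $|\gamma(t_j)|/t_j\le m:=|\gamma(t_k)|/t_k+V$ for $k\le j\le k'$. Hence \eqref{eq:three} gives $|v_j-v_{j+1}|\le C2^{-j/10}(\sqrt{A\sigma/L}+\sqrt\eps\,m)$. Sum over $j$, and note that $(\gamma(t_{k'})-\gamma(t_k))/(t_{k'}-t_k)$ is a convex combination of the $v_j$. For small $\eps$, the term $C\sqrt\eps\,V$ is absorbed into the left-hand side.
\end{proof}

The following statement is the core of the article.

\begin{proposition}\label{prop:meet}
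Almost surely, for every $r$ there are $T<\infty$ and $\eta>0$ with the following property. Any two geodesics that start in $[-r,r]^{1+d}$ and end in the cone $\{(t,y):t>T,\ |y|\le\eta t\}$ share a point of $\omega$ with time coordinate in $(r,T]$.
\end{proposition}

\begin{proof}
Let $\mathcal M_r$ be the event that such $T$ and $\eta$ exist. These events decrease in $r$, and their intersection is translation invariant. By ergodicity, it suffices to bound $\P(\mathcal M_r)$ from below uniformly in $r$.

We choose a small $\eps$, then a large $A$, then a large integer $n$, all independent of $r$. Finally we take $(\ell,\sigma_0)$ from Proposition~\ref{prop:input}(iii), large depending on everything else. Put $L=n\ell$ and $\sigma=Cn^{3/4}\sigma_0$, so that $\hu(t)\le\sigma(t/L)^{3/4}$ for $t\ge L$. Cells are taken at scale $(L,\sigma)$.

\emph{The environment outside $[L,2L)$.} For $p\in[-r,r]^{1+d}$, adding a straight segment shows that
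\[
G((r+1,0),(L,x))-C_r\le G(p,(L,x))\le G((-r-1,0),(L,x))+C_r .
\]
By Proposition~\ref{prop:input}(ii), we can therefore choose $A$ so that with probability at least $1/2$ the event $\mathcal S(A)$ holds and
\begin{equation}\label{eq:entrance}
\Big|G(p,(L,x))-\p L+\frac{|x|^2}{2L}\Big|\le2A\sigma+2\eps\frac{|x|^2}L\quad\text{ for all }p\in[-r,r]^{1+d},\ x\in\R^d .
\end{equation}
Call this event $\mathcal O$. It is independent of the environment in the slab $[L,2L)$.

\emph{A good slab attracts all geodesics.} Let $X$ be the copy of $X_{L,\sigma}$ in this slab, and suppose that $\mathcal O\cap\{X>g\}$ occurs. Put $\eta=\sqrt{\sigma/L}$. Let $\gamma$ be a geodesic from $p\in[-r,r]^{1+d}$ to a point of the cone with time coordinate $t$. Write $x,y,z$ for its positions at times $L,2L,8L$, and choose $k'$ with $t_{k'}\in(t/4,t/2]$. If $T$ is large enough, then \eqref{eq:three} and Lemma~\ref{lem:shape} give $|\gamma(t_{k'})|\le2\eta t$. Lemma~\ref{lem:straight} with $k=1$ then yields
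\begin{equation}\label{eq:z}
|z-y|\le C\sqrt{AL\sigma}+C\sqrt\eps\,|y| .
\end{equation}
There is a competitor from $p$ to $(8L,z)$ that crosses the slab between two points of $\square_0$ with $\hG>g$. By \eqref{eq:entrance}, $\mathcal S(A)$ and \eqref{eq:z}, it shows for small $\eps$ that
\[
G(p,(8L,z))\ge8\p L+g-CA\sigma-\frac{|y|^2}{10L}.
\]
On the other hand, splitting $\gamma$ at times $L$ and $2L$ gives
\[
G(p,(8L,z))\le8\p L+\hG((L,x),(2L,y))-\frac{|x|^2+|y-x|^2}{2L}+CA\sigma+C\eps\,\frac{|x|^2+|y|^2}L .
\]
Since $\frac12(|x|^2+|y-x|^2)\ge\frac16|x|^2+\frac15|y|^2$, we conclude that the piece $\gamma'$ of $\gamma$ in the slab satisfies
\begin{equation}\label{eq:witness}
H(\gamma')-\p L+\frac{|y-x|^2}{2L}>g-A'\sigma+d\sigma+\frac{|x|^2+|y|^2}{20L}
\end{equation}
for every sufficiently large constant $A'=A'(A)$.

Let $\mathcal F_g$ be the family of finite sets of marked points that, taken as the whole environment, admit a path across the slab satisfying \eqref{eq:witness}. The points of $\omega$ visited by $\gamma'$ form a member of $\mathcal F_g$. Let $\mathcal H_g$ be the event that $X>g$ and that $\omega$ does not contain two disjoint members of $\mathcal F_g$. We have shown that $\mathcal O\cap\mathcal H_g\subset\mathcal M_r$ up to a null set.

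\emph{Choice of $g$.} Write $\pi(g)=\P(X>g)$. For $a,a'\ge0$, Proposition~\ref{prop:input}(i) gives $\pi(a+a')\le C\pi(a)^{0.9}e^{-a'/(10\sigma)}$. Summing over the cells of $x$ and $y$, we get for $g\ge A'\sigma$
\[
\P(\omega\text{ contains a member of }\mathcal F_g)\le\sum_{I\in\Z^{2d}}\pi\Big(g-A'\sigma+\frac{\sigma|I|^2}{40}\Big)\le C_1\pi(g-A'\sigma)^{0.9}.
\]
Put $g_j=jA'\sigma$. Theorem~\ref{thm:BK} implies
\[
\P(\mathcal H_{g_j})\ge\pi(g_j)-C_1^2\pi(g_{j-1})^{1.8}.
\]
Take $A'$ so large that $\pi(g_1)\le1/e$ and $2C_1^2\pi(g_1)^{0.3}\le1$. Let $J=\lfloor n\sigma_0/(2A'\sigma)\rfloor$, which is of order $n^{1/4}$. By superadditivity and independence,
\[
\pi(g_J)\ge\P(\hG_\ell\ge\sigma_0)^n\ge c^n .
\]
Suppose that $\pi(g_j)<2C_1^2\pi(g_{j-1})^{1.8}$ for all $2\le j\le J$. Then $\pi(g_j)\le\pi(g_{j-1})^{1.5}$ for these $j$, so $\pi(g_J)\le\exp(-1.5^{J-1})$. This is impossible for large $n$. Hence some $j\le J$ satisfies $\P(\mathcal H_{g_j})\ge\pi(g_j)/2\ge c^n/2$. By independence, $\P(\mathcal M_r)\ge c^n/4$.
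\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (ii), let $p,q\in[-r,r]^{1+d}$ and let $z,z'$ lie in the cone of Proposition~\ref{prop:meet}. A geodesic from $p$ to $z$ meets one from $q$ to $z'$. Exchanging their tails gives
\[
G(p,z)+G(q,z')\le G(p,z')+G(q,z).
\]
The reverse inequality follows by symmetry. Thus $G(p,z)-G(q,z)$ does not depend on $z$, and we call it $\cB(p,q)$.

For (iii), Lemma~\ref{lem:shape} gives $G(p,(t,y))-G(p,(t,0))\le-|y|^2/(4t)+o(t)$, uniformly in $y$ and in $p\in[-r,r]^{1+d}$. For large $k$, the supremum in \eqref{eq:HJ} can therefore be restricted to $|y|\le\eta t_k$, and (ii) applies.

We turn to (i). By Proposition~\ref{prop:meet}, two rays with velocity zero share points of $\omega$ at arbitrarily late times. By Theorem~\ref{thm:known}(i), they agree from the first shared point on. For the same reason, the geodesics from a point $o\in\omega$ to $(2^N,0)$ agree on any bounded time interval once $N$ is large. So they converge to a ray $\gamma$.

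Apply Lemma~\ref{lem:straight} with $L=1$, noting that almost surely $\mathcal S(A)$ holds for some $A$. Letting $k'=N\to\infty$, we obtain for all large $k$
\begin{equation}\label{eq:ray}
\sup_{j\ge k}|v_j|\le C(\omega)\,2^{-k/10}\big(1+|\gamma(t_k)|/t_k\big).
\end{equation}
This shows first that $\gamma(t_j)/t_j$ is bounded, and then that $v_j\to0$. Hence $\gamma(t_j)/t_j\to0$. For $t\in[t_j,t_{j+1}]$, apply \eqref{eq:three} and Lemma~\ref{lem:shape} at the times $t_{j-1},t,t_{j+2}$. It follows that $\gamma$ has velocity zero.

Now let $p$ be arbitrary. For some $T$ and all large $t$, every geodesic from $p$ to $(t,\gamma(t))$ meets $\gamma$ by time $T$. A geodesic from $p$ to $(T,\gamma(T))$, followed by $\gamma$, is therefore a ray. This proves (i).

It remains to prove the last assertion. The function $\cB$ is additive, locally bounded and translation covariant. It satisfies $\cB(p,q)\ge G(p,q)$, with equality if $q$ lies on a ray from $p$ with velocity zero. So $\cB(\cdot,0)$ is a global solution with stationary increments.

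To find its slope, fix $s$, let $|y|,|y'|\le t_k$, and let $\gamma$ be a ray from $(s,y)$ with velocity zero. Lemma~\ref{lem:straight} shows that \eqref{eq:ray} holds for $\gamma$. Let $w$ be the mean velocity of $\gamma$ on $[s,t_k]$. Uniformly as $k\to\infty$, we have $|v_k|=o(1+|w|)$ by \eqref{eq:ray}, and $|w-v_k|=o(1+|w|+|v_k|)$ by \eqref{eq:three} and Lemma~\ref{lem:shape}. Thus $w=o(1)$. With $z=(t_k,\gamma(t_k))$, it follows that
\[
\cB((s,y),(s,y'))\le G((s,y),z)-G((s,y'),z)\le\frac{|y-y'|^2}{2t_k}+o(t_k).
\]
Set one of the two points to zero, and let $t_k$ be a large multiple of the norm of the other. We get $\cB((s,y),(s,0))=o(|y|)$.

Finally, let $\varphi$ be any stationary global solution with slope zero. The data $\varphi(t,\cdot)-\varphi(t,0)$ satisfy the hypothesis of (iii) in probability, hence almost surely along a subsequence. Thus $\varphi(p)-\varphi(q)=\cB(p,q)$.
\end{proof}

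\begin{remark}
Our argument does not cover positive temperature or the lattice model of~\cite{FJ}. The shear symmetry is used throughout Sections~\ref{sec:main} and~\ref{sec:scales}, and Section~\ref{sec:var} needs hard constraints and log-concave marks. We also obtain no rate of coalescence.
\end{remark}

\section{Proof of Proposition~\ref{prop:input}}\label{sec:scales}

The proof relies on the following bound, which is proved in Section~\ref{sec:var}.

\begin{proposition}\label{prop:var}
There is $\theta\in(0,1/4)$ such that $\Var(\hG_t)\ge t^{4\theta}$ for all large $t$.
\end{proposition}

We measure upward fluctuations by
\[
Y_t=\sup_{0\le s<s'\le t}\ \sup_{x,y}\Big\{G((s,x),(s',y))-\p(s'-s)-\frac{|x|^2+|y|^2}{100t}\Big\},
\]
which is non-negative and non-decreasing in $t$. For $t\ge1$, define
\[
u(t)=\inf\{\sigma\ge1:\E[e^{Y_t/\sigma}]\le2\},\qquad\hu(t)=\sup_{1\le s\le t}u(s)(t/s)^\theta .
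\]

Extend each path by straight segments, of duration between $1$ and $2$, to points of $\Z\times\Z^d$. This shows that $Y_t$ is at most $C$ plus the maximum of $\hG((i,a),(j,a'))-(|a|^2+|a'|^2)/(200t)$ over integers $-1\le i<j\le t+2$ and $a,a'\in\Z^d$. By Theorem~\ref{thm:known}(iii), $\E[e^{cY_t/\sqrt t}]\le t^C$ for $t\ge2$. Jensen's inequality gives $u(t)\le Ct^{2/3}$, and hence $\hu(t)\le Ct^{2/3}$.

Fix a scale $(t,\sigma)$ and put $\delta=\sqrt{t\sigma}$. Let $Y^{i,j}$ be the copy of $Y_t$ obtained by shearing the line from $(0,\delta i)$ to $(t,\delta j)$ onto the time axis. For $x\in\square_i$, $y\in\square_j$ and $0\le s<s'\le t$, we have
\begin{align}
\hG((0,x),(t,y))&\le Y^{i,j}+C\sigma,\label{eq:cover1}\\
G((s,x),(s',y))-\p(s'-s)&\le Y^{i,j}+C\sigma-\sigma|j-i|^2/4.\label{eq:cover2}
\end{align}
The first bound is immediate, and it implies Proposition~\ref{prop:input}(i). For the second, let $w=\delta(j-i)/t$. The original value of $G$ exceeds the sheared value by
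\[
-w\cdot(y-x)+|w|^2(s'-s)/2\le-\sigma|j-i|^2/2+C\sigma|j-i|,
\]
and both sheared endpoints have norm at most $\delta(|j-i|+\sqrt d)$.

Cut a path at the multiples of $t$, apply \eqref{eq:cover2} in each slab, and sum over the sequences of cells. Since the slabs are independent, we obtain for every integer $K$
\begin{equation}\label{eq:coarse}
\E[e^{Y_{Kt}/\sigma}]\le C_K\quad\text{ if }\sigma\ge u(t).
\end{equation}

The next two lemmas show that downward fluctuations are controlled by upward ones.

\begin{lemma}\label{lem:tube}
Let $\sigma\ge2u(t)$. With probability at least $c$, there is a path from $\{0\}\times\square_0$ to $\{t\}\times\square_0$ that stays within distance $C\sqrt{t\sigma}$ of the time axis and has $H\ge\p t-C\sigma$.
\end{lemma}

\begin{proof}
Write $X=X_{t,\sigma}$. Cutting at the multiples of $t$ and summing over cells gives
\[
e^{\E[\hG_{Kt}]/\sigma}\le\E[e^{\hG_{Kt}/\sigma}]\le(C\,\E[e^{X/\sigma}])^K .
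\]
Since $\E[\hG_{Kt}]=o(K)$, we have $\E[e^{X/\sigma}]\ge1/C$. By \eqref{eq:cover1}, $\E[e^{2X/\sigma}]\le C$. The Paley--Zygmund inequality now shows that, with probability at least $c$, some path between the two cells has $H\ge\p t-C\sigma$. If this path visits $\square_i$, then \eqref{eq:cover2} gives $Y^{0,i}+Y^{i,0}\ge\sigma|i|^2/2-C\sigma$. For large $R$, the probability that this happens for some $|i|\ge R$ is at most $c/2$.
\end{proof}

\begin{lemma}\label{lem:moments}
For $b\ge1$, $t\ge1$ and $\sigma\ge\hu(t)$, we have $\big\|\sup_{x,y\in\square_0}|\hG((0,x),(t,y))|\big\|_b\le C_b\sigma$.
\end{lemma}

\begin{proof}
By \eqref{eq:cover1}, we only need to treat the negative part, and we may assume $b\ge2d/\theta$. Fix $K\ge4$ with $4K^{-\theta/2}\le1/2$. We prove a bound $C_*\sigma$ by induction on $\lfloor\log_Kt\rfloor$. For $t<K$, it follows from $-\hG\le\p t$.

For $t\ge K$, put $t'=t/K$ and $\sigma'=K^{-\theta}\sigma\ge\hu(t')$. In the middle slab $[t',t-t']$, apply Lemma~\ref{lem:tube} with $2\sigma$ to a sequence of disjoint parallel tubes, spaced at distance $C\sqrt{t\sigma}$. These trials are independent, so the index $N$ of the first success is dominated by a geometric variable. We obtain a path across the middle slab with $H\ge\p(t-2t')-C\sigma$. Its endpoints $z,z'$ have norm at most $CN\sqrt{t\sigma}$ and depend only on that slab. For $x,y\in\square_0$, it follows that
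\[
-\hG((0,x),(t,y))\le CKN^2\sigma-\hG((0,x),(t',z))-\hG((t-t',z'),(t,y)).
\]
The cell $\square_0$ is covered by at most $(2K)^d$ cells at scale $(t',\sigma')$. Condition on the middle slab and use the induction hypothesis. The supremum of the positive part of each of the last two terms then has $L^b$ norm at most
\[
(2K)^{d/b}C_*\sigma'\le2K^{-\theta/2}C_*\sigma\le C_*\sigma/4 .
\]
This closes the induction if $C_*$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:input}]
Part (ii) follows from Lemma~\ref{lem:moments} with exponent $b+d$, Markov's inequality and the bound $\sum_{I\in\Z^{2d}}(A+\eps|I|^2)^{-b-d}\le C_b\eps^{-d}A^{-b}$. It remains to prove (iii).

\emph{Choice of the scale.} By Lemma~\ref{lem:moments} and Proposition~\ref{prop:var}, $\hu(t)\ge ct^{2\theta}$. So $u(t)/t^\theta$ is unbounded along powers of two. Let $t_0$ be a power of two at which this ratio sets a record. Let $\ell$ maximize $u(t)/t^{3/4}$ over powers of two $t\ge t_0$, and put $\sigma=u(\ell)$. Since $u$ is monotone,
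\begin{equation}\label{eq:good}
\hu(t)\le2\sigma(t/\ell)^\theta\ \text{ for }t\le\ell,\qquad\hu(t)\le2\sigma(t/\ell)^{3/4}\ \text{ for }t\ge\ell .
\end{equation}
Both $\ell$ and $\sigma$ tend to infinity with $t_0$. By the definition of $u$, we have $\E[e^{2Y_\ell/\sigma}]>2$. By \eqref{eq:good} and \eqref{eq:coarse}, applied with a constant $K$ such that $2K^{-\theta}\le1/4$, we have $\E[e^{4Y_\ell/\sigma}]\le C$. The Cauchy--Schwarz inequality gives
\[
\P(Y_\ell>\sigma/10)\ge c_0>0 .
\]

\emph{Fixing the endpoints.} Let $K$ be a new large integer, and use cells at the scale $(t',\sigma')=(\ell/K,2K^{-\theta}\sigma)$. Consider the $K+2$ slabs of length $t'$ that make up $[-t',\ell+t']$. Let $\mathcal G$ be the event that, in each slab and for all $i,j$, both $Y^{i,j}$ and the supremum of $|\hG|$ over $\square_i\times\square_j$ are at most
\[
\sigma'\big(K^{\theta/2}+K^{-3}(|i|^2+|j|^2)\big).
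\]
By \eqref{eq:good} and Lemma~\ref{lem:moments} with a large $b$, we have $\P(\mathcal G^c)\le c_0/2$ for large $K$.

Suppose that $\mathcal G$ holds and that a path on $[s,s']$ witnesses $Y_\ell>\sigma/10$. Let $\square_{i_0}$ contain its starting point $x$, and let $\square_{i_1}$ contain its position when it leaves the first slab or ends. By \eqref{eq:cover2}, this first piece together with the penalty $|x|^2/(100\ell)$ contributes at most
\[
CK^{\theta/2}\sigma'-\sigma'\Big(\frac{|i_1-i_0|^2}4+\frac{|i_0|^2}{200K}-\frac{|i_0|^2+|i_1|^2}{K^3}\Big)\le CK^{-\theta/2}\sigma-3K^{-2}\sigma'|i_1|^2 .
\]
In particular, $[s,s']$ contains a multiple of $t'$. Let $r_1\le r_2$ be the first and the last one, and let $\square_{i_1},\square_{i_2}$ contain the positions of the path at these times. The last piece obeys the same bound, with $i_2$ in place of $i_1$.

Replace the first piece by a geodesic from $(r_1-t',\sqrt{t'\sigma'}\,i_1)$, and the last piece by a geodesic to $(r_2+t',\sqrt{t'\sigma'}\,i_2)$. On $\mathcal G$, each new piece has $H-\p t'\ge-CK^{-\theta/2}\sigma-2K^{-3}\sigma'|i|^2$, where $i$ is its cell. For large $K$, the value of $\hG$ between the two new endpoints is therefore at least $\sigma/20+K^{-2}\sigma'(|i_1|^2+|i_2|^2)$. Thus
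\[
\frac{c_0}2\le\sum_{r_1\le r_2}\ \sum_{I\in\Z^{2d}}\P\Big(\hG_{r_2-r_1+2t'}\ge\frac\sigma{20}+2K^{-2-\theta}\sigma|I|^2\Big).
\]
By Lemma~\ref{lem:moments} and \eqref{eq:good}, this series converges uniformly in $\ell$. So one of its terms is bounded below by a constant. That is, $\P(\hG_{\ell'}\ge\sigma/20)\ge c$ for some $\ell'\in[2\ell/K,3\ell]$. By \eqref{eq:good}, the pair $(\ell',\sigma/20)$ satisfies (iii).
\end{proof}

\section{Proof of Proposition~\ref{prop:var}}\label{sec:var}

Given the geodesic and the marks off it, the marks on it are independent variables conditioned on lower bounds for their interval sums. We first state a result about such laws.

For an integer interval $I=(b,c]\subset(0,n]$ and $w\in\R^n$, write $w(I)=\sum_{s\in I}w_s$. Given thresholds $\alpha_I\in[-\infty,\infty)$, put
\[
Z(\alpha)=\rho^{\otimes n}\big(w(I)\ge\alpha_I\text{ for all }I\big).
\]
When $Z(\alpha)>0$, let $Q$ be the conditioned measure and $E$ its expectation.

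\begin{proposition}\label{prop:1d}
For every $D\ge1$ there are $\chi>0$ and $n_0$ such that the following holds for all $n\ge n_0$, all $h_0>0$ and all log-concave densities $\rho$. Suppose that $Z(\alpha)>0$ and that
\begin{enumerate}
\item[(a)] for each $a$, deleting all constraints with $I\supset\{a,a+1\}$ multiplies $Z$ by at most $n^D$;
\item[(b)] $Q(\rho(w_s+h_0)\ge\rho(w_s)/e)\ge1/2$ for each $s$.
\end{enumerate}
Then $\Var_Q(w((0,n]))\ge h_0^2n^\chi$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:var}]
Condition on the locations of $\omega$. Consider a chain $z_1,\dots,z_n$ of points of $\omega$, ordered in time, from $(0,0)$ to $(t,0)$. Let $w_s=M_{z_s}$. Any other chain differs from it by detours between consecutive shared points, and the gains of these detours add up. So the chain is the geodesic if and only if no single detour is profitable.

Detours that omit exactly the points $z_s$, $s\in I$, give a constraint $w(I)\ge\alpha_I$, where $\alpha_I$ depends only on the marks off the chain. Detours that omit no point give conditions that do not involve $w$. Hence, given the geodesic and the marks off it, $w$ has law $Q$. Moreover, $\hG_t$ equals $w((0,n])$ plus a constant.

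Let $\Lambda=[0,t]\times[-t\log t,t\log t]^d$. The kinetic energy of the geodesic is at most $\Sigma_t$, so with high probability the geodesic stays in $\Lambda$. With high probability, $\Lambda$ contains at most $t^{d+2}$ points of $\omega$, and all their marks are at most $\log t$. By superadditivity and the law of large numbers, $G((0,0),(t,0))\ge ct$ with high probability, so $n\ge\sqrt t$. By Markov's inequality and our assumption on $U$, condition (b) holds with high probability for $h_0=(\log t)^{-C}$.

Let $Z^a$ be the value of $Z$ after the deletion in (a). A chain that satisfies all remaining conditions consists of the geodesic to $z_a$ and the geodesic from $z_a$, so it is determined by $z_a$. Summing over chains in $\Lambda$, we see that the conditional expectation of $\1\{\text{the geodesic stays in }\Lambda\}\sum_aZ^a/Z$ is at most $|\omega\cap\Lambda|^2$. So (a) holds with high probability for $D=4d+10$. The claim follows, since the variance dominates the mean of the conditional variance.
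\end{proof}

In the rest of this section we prove Proposition~\ref{prop:1d}. We rescale so that $h_0=1$, and we write $\mathsf V=\Var_Q(w((0,n]))$. The idea is as follows. If $\mathsf V$ is small, then at most scales it costs about the same to raise the weights in one place as in another. One can then lower the weights at all these scales to the right of a single site, and this releases more mass than (a) allows.

We use two classical facts. By the first, $Z$ is log-concave in $\alpha$.

\begin{thmx}[\cite{Pre,KR}]\label{thm:marg}
Marginals of log-concave functions are log-concave. If $f\ge0$ satisfies $f(a\vee a')f(a\wedge a')\ge f(a)f(a')$ for all $a,a'\in\R^k$, then so do its marginals.
\end{thmx}

Consider disjoint intervals $W_i$, called \emph{windows}, and subintervals $J_i\subset W_i$. Fix the weights outside $\bigcup_iJ_i$. Let $q_i$ be the density of $y_i=w(J_i)$ under $\rho^{\otimes J_i}$ restricted to the constraints with $I\subset W_i$. It depends only on the fixed weights in $W_i$. Fill the $J_i$ independently according to these restricted measures, conditioned on their sums. Let $N_\alpha(y)$ be the probability that all the other constraints then hold. The mass of the constraint set with sums $y$ is $N_\alpha(y)\prod_iq_i(y_i)$.

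\begin{lemma}\label{lem:window}
For $h_i\ge0$, put $\beta^h_I=\sum_ih_i\1\{I\cap J_i\neq\emptyset,\ I\not\subset W_i\}$. If all $q_i(y_i)$ and $q_i(y_i+h_i)$ are positive, then
\[
N_\alpha(y)\le N_\alpha(y+h)\le N_{\alpha-\beta^h}(y).
\]
\end{lemma}

\begin{proof}
Let $0=S_0,\dots,S_k$ be the partial sums in $J_i$. Their density is a product of log-concave functions of differences $S_j-S_{j'}$. It is therefore translation invariant and satisfies the lattice inequality in Theorem~\ref{thm:marg}, as do its marginals. Hence the law of $S_j$ given $S_0,\dots,S_{j-1},S_k$ is translation covariant and stochastically increasing in these variables.

Sample the $S_j$ successively by quantiles, once with total $y_i$ and once with total $y_i+h_i$. This gives a coupling with $S\le S'\le S+h_i$. So every initial or final sum in $J_i$ increases by an amount in $[0,h_i]$. An interval $I\not\subset W_i$ can meet $J_i$ only in an initial or final piece.
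\end{proof}

For an interval $B$, let $f_B(w',y)$ be the joint density under $Q$ of the weights $w'$ outside $B$ and of $y=w(B)$. For $h,x\ge0$, define
\[
L^h_B=\frac{f_B(w',y-h)}{f_B(w',y)},\qquad
S_B(h,x)=E\min\{L_B^h,e^x\}=\iint\min\{f_B(w',y),e^xf_B(w',y+h)\}\,dw'dy .
\]
The measure $L_B^hQ$ has mass at most one. It is obtained by raising $w(B)$ by $h$ and resampling inside $B$. We record three properties.
\begin{enumerate}
\item[(S1)] Suppose that the image of a measure $LQ$ under $(w',w(B))$ has density at most $f_B(w',y-h)$. Then $S_B(h,x)\ge E\min\{L,e^x\}$ by Jensen's inequality. This applies to $L=L^h_{B'}$ with $B'\subset B$, and to averages of such functions. In particular, $S_B$ increases with $B$.
\item[(S2)] By Theorem~\ref{thm:marg}, $S_B$ is log-concave in $h$. Since $S_B(0,x)=1$, we have $S_B(\lambda h,x)\ge S_B(h,x)^\lambda$ for $\lambda\in[0,1]$.
\item[(S3)] We have $S_B(1,1)\ge1/2$, by (b) and (S1). We also have $S_B(h,x)\le4e^x\mathsf V/h^2$, by (S1) and Chebyshev's inequality for $w((0,n])$.
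\end{enumerate}

Let $\eps=1/100$, $\delta=\eps/6$ and $\eta=\eps^2/24$. Fix an absolute constant $K=6k\ge2^{44}$ with $(\eps/2)^{2/k}\ge1-\delta$. A \emph{block} is an interval $(iK^j,(i+1)K^j]$. Its \emph{children} $B_1,\dots,B_K$ are the blocks of the next smaller size inside it, from left to right.

\begin{lemma}\label{lem:compound}
If $S_{B_j}(h,x)\ge1-\delta$ for all children of $B$, then $S_B(kh,\,kx'+K)\ge1-\eps$, where $x'=3x+\log(8/\delta)$.
\end{lemma}

\begin{proof}
Consider first a single window consisting of three consecutive children $B^-,J,B^+$. Put $e^\pm_I=\1\{I\supset B^\pm\}$, so that $\beta^h\le he^-+he^+$. Where $L^h_{B^\pm}>0$, all constraints containing $B^\pm$ have slack at least $h$. Thus $Z(\alpha+he^\pm)\ge e^{-x}Z(\alpha)/2$. By log-concavity of $Z$,
\[
E\Big[\frac{N_{\alpha-\beta^h}(y)}{N_\alpha(y)}\Big]\le\frac{Z(\alpha-he^--he^+)}{Z(\alpha)}\le4e^{2x}.
\]
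The hypothesis also gives $f_J(w',y+h)\ge e^{-x}f_J(w',y)/2$ with probability at least $1-2\delta$. By Markov's inequality and Lemma~\ref{lem:window}, we get $q(y+h)\ge e^{-x'}q(y)$ with probability at least $1-3\delta$.

Now divide $B$ into $2k$ such windows. With probability at least $1-6\delta$, the last inequality holds in at least $k$ of them. Choose $k$ of these and raise their middle sums by $h$. By Lemma~\ref{lem:window}, the joint density of the outside weights and the $2k$ middle sums drops by a factor of at most $e^{kx'}$. There are at most $e^K$ possible choices. So the resulting measure has mass at least $1-\eps$ and density at most $e^{kx'+K}$ with respect to $Q$. Apply (S1).
\end{proof}

Let $x_1\ge1$ be a large constant depending on $D$, and put $x_2=k(3x_1+3+\log(8/\delta))+K+1$. With $h$ ranging over $1,2,4,\dots$, define
\[
h(B)=\min\{h:S_B(h,x_1)\le\eps\},\qquad\Phi(B)=\sum_h\int_0^{x_2}S_B(h,x)\,dx .
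\]
Both quantities increase with $B$. By (S3), $h(B)\ge2$ and
\begin{equation}\label{eq:Phi}
\Phi(B)+\log_2h(B)\le C(x_1)(1+\log^+\mathsf V).
\end{equation}
Call a block $B$ \emph{quiet} if $\Phi(B)-\Phi(B_j)\le\eta$ for all $j$.

For a block $B'=(b',c']$ and an integer $c_0\ge c'$, let
\[
\Gamma(B')=\min\{w((b,c])-\alpha_{(b,c]}:\ b'\le b\le c',\ c\ge c_0,\ c>b\}.
\]
This is the least slack among the constraints that start in $B'$ and reach $c_0$. It is concave in $w$ and non-negative under $Q$. It is either always finite or always infinite, and it does not decrease when we pass to a child.

\begin{lemma}\label{lem:quiet}
Let $B$ be quiet and $h=h(B)$.
\begin{enumerate}
\item[(i)] For each $c_0$ at or beyond the right end of $B$, all but at most one of the children $B_2,B_4,\dots,B_{K-2}$ satisfy $E\Gamma(B_j)\ge E\Gamma(B)+h/16$.
\item[(ii)] For $J=B_K$ and any window $W\supset J$ disjoint from $B_1$, we have $Q(q(y-h)\ge e^{x_1}q(y))\ge0.9$.
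\end{enumerate}
\end{lemma}

\begin{proof}
For each dyadic height and each $x\le x_2-1$, quietness gives $S_{B_j}(\cdot,x+1)\ge S_B(\cdot,x)-\eta$. Thus $S_{B_j}(h/2,x_1+1)\ge\eps/2$, and (S2) gives $S_{B_j}(h/k,x_1+1)\ge1-\delta$. Lemma~\ref{lem:compound} yields $S_B(h,x_2-1)\ge1-\eps$. Therefore
\begin{equation}\label{eq:range}
S_{B_j}(h,x_1)\le\eps,\qquad S_{B_j}(h,x_2)\ge1-2\eps .
\end{equation}

Write $L_j=L^h_{B_j}$ and $\psi(L)=\int_0^{x_2}\min\{L,e^x\}\,dx$. This function is concave, and $\psi''(L)=-1/L$ on $(1,e^{x_2})$. Let $\widetilde L_j$ be the point of $[1,e^{x_2}]$ nearest to $L_j$. By (S1) and quietness,
\[
\eta\ge E\Big[\psi\Big(\frac{L_i+L_j}2\Big)-\frac{\psi(L_i)+\psi(L_j)}2\Big]\ge E\Big[\frac{(\widetilde L_i-\widetilde L_j)^2}{8\max\{\widetilde L_i,\widetilde L_j\}}\Big].
\]
The maximum has mean at most $3$, so the Cauchy--Schwarz inequality gives $E|\widetilde L_i-\widetilde L_j|\le\eps$. By \eqref{eq:range}, we have $E\min\{L_j,1\}\le\eps$, $E(L_j-e^{x_2})^+\le2\eps$ and $EL_j\ge1-2\eps$. Hence
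\begin{equation}\label{eq:close}
E|L_i-L_j|\le7\eps\quad\text{ for all }i,j .
\end{equation}

For (i), suppose that two of the listed children, $B_i$ and $B_j$ with $i<j$, violate the inequality. Then $\Theta=\Gamma(B_i)-\Gamma(B_j)$ is finite and $E|\Theta|<h/8$. Raising $B_{i+1}$ adds $h$ to $\Theta$, whereas raising $B_1$ leaves it unchanged. So \eqref{eq:close} gives
\[
Q(|\Theta+h|<h/2)\ge Q(|\Theta|<h/2)-9\eps .
\]
The two events are disjoint, so $Q(|\Theta|\ge h/2)\ge1/4$. This is a contradiction.

For (ii), put $R=q(y-h)/q(y)$. By Lemma~\ref{lem:window}, $R\ge L_K$. Since $R$ depends only on weights outside $B_1$,
\[
Q(R\ge e^{x_1})\ge E[L_1;\,L_K\ge e^{x_1}]\ge E[L_K;\,L_K\ge e^{x_1}]-7\eps\ge1-10\eps .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:1d}]
Suppose that $\mathsf V<n^\chi$. Let $m=1024$, and let $N$ be the largest even integer with $K^{N(m+1)+1}\le n$. Then $N$ is of order $\log n$.

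\emph{A nested sequence of blocks.} Start from $(0,K^{N(m+1)+1}]$ and pass to a child $N(m+1)$ times. From a block that is not quiet, move to a child where $\Phi$ is smaller by more than $\eta$. From a quiet block, move to a uniformly chosen child among $B_2,B_4,\dots,B_{K-2}$.

Group the blocks into $N$ \emph{units} of $m+1$ consecutive blocks, numbered from $0$. Let $T_i\supset T_i'$ be the first and last blocks of unit $i$, and let $T_N$ be the final block. The heights $h_i=h(T_i)$ are non-increasing. Call unit $i$ \emph{regular} if all its blocks are quiet and $h_{i+1}=h_i$. By \eqref{eq:Phi}, at most $N/100$ units are irregular, provided that $\chi$ is small and $n$ is large, depending on $x_1$.

For $j\ge i$, say that unit $j$ \emph{fails for $i$} if one of its $m$ internal steps goes from a quiet block to the exceptional child in Lemma~\ref{lem:quiet}(i), where $c_0$ is the right end of $T_i$. Given the earlier steps, this has probability at most $2^{-32}$. Call a segment $[i,j]$ of units \emph{poor} if more than half of its units are irregular or fail for $i$. Discard every unit that lies in a poor segment.

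The segments in which more than a quarter of the units are irregular cover at most $8N/100$ units, as one sees by passing to a subcover with overlap at most two. The segments in which more than a quarter of the units fail have expected total length at most $N\sum_{l\ge1}l\,2^l2^{-8l}\le N/100$. We can therefore fix an outcome in which at most $N/10$ units are discarded. All retained units are regular. Let $\wt[i,j]$ be the sum of $h_l$ over the retained units $l\in[i,j]$.

\emph{Constraints that span many units have slack.} Say that $(b,c]$ \emph{spans} unit $i$ if $b$ lies in $T_i'$ or is its left end, and $c$ is at or beyond the right end of $T_i$. The units spanned by a constraint form a segment. Let $\Gamma_{[i,j]}$ be the least slack among the constraints that span $[i,j]$.

By Lemma~\ref{lem:quiet}(i), each regular unit $l\in[i,j]$ that does not fail for $i$ contributes at least $mh_l/16=64h_l$ to $E\Gamma_{[i,j]}$. In every segment $[i,j']$, such units are at least half as numerous as the retained ones. Indeed, a poor segment has no retained units. Since $h_l$ is non-increasing, summation by parts gives
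\begin{equation}\label{eq:mean}
E\Gamma_{[i,j]}\ge32\wt[i,j].
\end{equation}

We claim that there is a family $\mathcal I$ of at most $3N$ segments such that every segment of weight $a>0$ contains a member of weight at least $a/16$. Put all singletons into $\mathcal I$. For each $g\in2^\Z$, add a maximal family of disjoint segments that have weight in $[g,2g)$ and consist of units of weight less than $g$. The number of added segments is at most $\sum_l\sum_{g>h_l}h_l/g\le2N$. Given a segment of weight $a$, take $g\in(a/16,a/8]$. Either the segment contains a unit of weight at least $g$, or by maximality it contains a member of the family for $g$. This proves the claim.

Next we show that
\begin{equation}\label{eq:joint}
Q\big(\Gamma_\iota\ge\tfrac12E\Gamma_\iota\text{ for all }\iota\in\mathcal I\big)\ge e^{-6N}.
\end{equation}
We may ignore those $\iota$ with $E\Gamma_\iota\in\{0,\infty\}$. The function $\phi(a)=Q(\Gamma_\iota\ge a_\iota E\Gamma_\iota/2\text{ for all }\iota)$ is log-concave and non-increasing. The integers $\xi_\iota=\lfloor2\Gamma_\iota/E\Gamma_\iota\rfloor\ge0$ have means in $[1,2]$, so each has entropy at most $2$. Moreover, $\phi(a)\ge Q(\xi=a)$. Jensen's inequality gives $\log\phi(1,\dots,1)\ge E\log\phi(\xi)\ge-6N$, which is \eqref{eq:joint}.

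By \eqref{eq:mean}, on the event in \eqref{eq:joint} the slack of every constraint is at least the weight of the segment that it spans.

\emph{Lowering the weights.} Consider the even $i$ for which units $i$ and $i+1$ are both retained. There are $R\ge N/4$ of them. Let $J_i$ be the last child of $T_i'$, and let the window $W_i$ run from the right end of $T_{i+1}'$ to the right end of $T_i$. These windows are disjoint, and $W_i$ avoids the first child of $T_i'$. Let $\beta=\beta^h$ be as in Lemma~\ref{lem:window}, with the heights $h_i$.

Put $r_i=q_i(y_i-h_i)/q_i(y_i)$. Lowering the sums in any subset $\mathcal J$ of the windows and applying Lemma~\ref{lem:window}, we get $Z(\alpha-\beta)\ge Z(\alpha)E\prod_{i\in\mathcal J}r_i$. Average over $\mathcal J$, and then use Jensen's inequality and Lemma~\ref{lem:quiet}(ii):
\begin{equation}\label{eq:gain}
Z(\alpha-\beta)\ge2^{-R}Z(\alpha)\,E\prod_i(1+r_i)\ge Z(\alpha)\,e^{R(0.9x_1-1)} .
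\end{equation}

Let $\beta'_I=\beta_I\1\{I\not\supset T_N\}$. Suppose that $I$ does not contain $T_N$, meets $J_i$, and is not inside $W_i$. If it leaves $W_i$ on the right, then it spans unit $i$. If it leaves on the left, then it spans unit $i+1$. Both units have height $h_i$. So $\beta_I'$ is at most the weight of the segment spanned by $I$, and \eqref{eq:joint} gives
\[
Z(\alpha+\beta')\ge e^{-6N}Z(\alpha).
\]
Finally, $\beta-\beta'$ is supported on intervals that contain $T_N$. By log-concavity and (a),
\[
Z(\alpha-\beta)\,Z(\alpha+\beta')\le Z\big(\alpha-\tfrac12(\beta-\beta')\big)^2\le n^{2D}Z(\alpha)^2 .
\]
Together with \eqref{eq:gain}, this yields $\frac N4(0.9x_1-1)-6N\le2D\log n$. Since $N$ is of order $\log n$, this is false if $x_1$ was chosen large enough depending on $D$.
\end{proof}

\section*{Appendix: Known results}

For $d=1$ and constant marks, statements similar to Theorem~\ref{thm:known} are in~\cite{BCK}. We include the short argument for our setting.

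\begin{proof}[Proof of Theorem~\ref{thm:known}]
Let $\phi\ge0$ satisfy $\E[\phi(M)]<\infty$. Sum over the chains $z_i=(s_i,x_i)\in\omega$ with $0<s_1<\dots<s_k<t$, where $z_0=(0,0)$. By the Mecke formula,
\begin{equation}\tag{A.1}\label{eq:chains}
\E\Big[\sum\prod_{i=1}^k\phi(M_{z_i})\,e^{-\frac{|x_i-x_{i-1}|^2}{2(s_i-s_{i-1})}}\Big]\le e^{Ct}\sum_{k\ge0}\Big(\E[\phi(M)]\int_0^\infty e^{-Cs}(2\pi s)^{d/2}ds\Big)^k\le2e^{Ct},
\end{equation}
if $C$ is large enough depending on $\phi$.

Take $\phi(M)=e^M$. Then only finitely many chains have Hamiltonian above a given level. This extends to all starting points by adding a straight segment from a point of $\Z\times\{0\}$. So geodesics exist. Uniqueness holds because the marks have a density. This proves (i).

Write $G_t=G((0,0),(t,0))\ge0$. The function $\E[G_t]$ is superadditive and positive, and it is at most linear by \eqref{eq:chains}. Hence $\p$ exists and $\E[\hG_t]\le0$. A shear changes the kinetic energy of a path by an amount that depends only on its endpoints, which gives the covariance in (ii). The lower bound in (ii) comes from the straight path.

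For (iii), note that the geodesic has $H\ge0$. So \eqref{eq:chains} with $\phi(M)=e^{2M}$ bounds $\E[e^{\Sigma_t}]$. With $\phi(M)=e^{M+cM^2}$ it gives $\E[e^{cV}]\le e^{Ct}$, where $V$ is the sum of the squared marks on the geodesic.

Let $D_zF$ be the change in $F$ when a marked point $z$ is added. Wu's inequality~\cite{Wu} states that
\[
\operatorname{Ent}(e^F)\le\E\Big[e^F\int\big((D_zF-1)e^{D_zF}+1\big)\,dz\Big],
\]
where $dz$ is the intensity measure. Apply it to $F=\lambda G_t$. Here $D_zF\ge0$, so the integrand is at most $(D_zF)^2e^{D_zF}/2$. Removing a point changes $G_t$ only if the point is on the geodesic, and then by at most its mark. The Mecke formula and the variational inequality for entropy give
\[
2\operatorname{Ent}(e^F)\le\E[e^F\lambda^2V]\le\operatorname{Ent}(e^F)+\E[e^F]\log\E[e^{\lambda^2V}].
\]
For $\lambda^2\le c$, Jensen's inequality bounds the last logarithm by $C\lambda^2t$. Herbst's argument now yields $\E[e^{\lambda(G_t-\E[G_t])}]\le e^{C\lambda^2t}$.
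\end{proof}

\begin{thebibliography}{99}

\bibitem{Ale97} K.~S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.}, 25:30--55, 1997.

\bibitem{Ale23} K.~S. Alexander. Geodesics, bigeodesics, and coalescence in first passage percolation in general dimension. \emph{Electron. J. Probab.}, 28, 2023.

\bibitem{Bak} Y.~Bakhtin. Inviscid Burgers equation with random kick forcing in noncompact setting. \emph{Electron. J. Probab.}, 21, 2016.

\bibitem{BCK} Y.~Bakhtin, E.~Cator, and K.~Khanin. Space-time stationary solutions for the Burgers equation. \emph{J. Amer. Math. Soc.}, 27:193--238, 2014.

\bibitem{BK} Y.~Bakhtin and K.~Khanin. On global solutions of the random Hamilton--Jacobi equations and the KPZ problem. \emph{Nonlinearity}, 31:R93--R121, 2018.

\bibitem{BL} Y.~Bakhtin and L.~Li. Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation. \emph{Comm. Pure Appl. Math.}, 72:536--619, 2019.

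\bibitem{BHS} R.~Basu, C.~Hoffman, and A.~Sly. Nonexistence of bigeodesics in planar exponential last passage percolation. \emph{Comm. Math. Phys.}, 389:1--30, 2022.

\bibitem{BSS} R.~Basu, V.~Sidoravicius, and A.~Sly. Rotationally invariant first passage percolation: concentration and scaling relations. Preprint, 2023.

\bibitem{BC} E.~Bates and S.~Chatterjee. Fluctuation lower bounds in planar random growth models. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 56:2406--2427, 2020.

\bibitem{vdB} J.~van den Berg. A note on disjoint-occurrence inequalities for marked Poisson point processes. \emph{J. Appl. Probab.}, 33:420--426, 1996.

\bibitem{Cha} S.~Chatterjee. A general method for lower bounds on fluctuations of random variables. \emph{Ann. Probab.}, 47:2140--2171, 2019.

\bibitem{CY} F.~Comets and N.~Yoshida. Brownian directed polymers in random environment. \emph{Comm. Math. Phys.}, 254:257--287, 2005.

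\bibitem{EKMS} W.~E, K.~Khanin, A.~Mazel, and Ya.~Sinai. Invariant measures for Burgers equation with stochastic forcing. \emph{Ann. of Math.}, 151:877--960, 2000.

\bibitem{FJ} R.~Fukushima and S.~Junk. On large deviation rate functions for a continuous-time directed polymer in weak disorder. arXiv preprint, 2020.

\bibitem{HN} C.~D. Howard and C.~M. Newman. Geodesics and spanning trees for Euclidean first-passage percolation. \emph{Ann. Probab.}, 29:577--623, 2001.

\bibitem{IK} R.~Iturriaga and K.~Khanin. Burgers turbulence and random Lagrangian systems. \emph{Comm. Math. Phys.}, 232:377--428, 2003.

\bibitem{JRS} C.~Janjigian, F.~Rassoul-Agha, and T.~Sepp\"al\"ainen. Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433, 2026.

\bibitem{JL} S.~Junk and H.~Lacoin. Strong disorder and very strong disorder are equivalent for directed polymers. arXiv:2402.02562, 2024.

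\bibitem{KR} S.~Karlin and Y.~Rinott. Classes of orderings of measures and related correlation inequalities. I. \emph{J. Multivariate Anal.}, 10:467--498, 1980.

\bibitem{Kif} Y.~Kifer. The Burgers equation with a random force and a general model for directed polymers in random environments. \emph{Probab. Theory Related Fields}, 108:29--65, 1997.

\bibitem{LN} C.~Licea and C.~M. Newman. Geodesics in two-dimensional first-passage percolation. \emph{Ann. Probab.}, 24:399--410, 1996.

\bibitem{New} C.~M. Newman. A surface view of first-passage percolation. In \emph{Proceedings of the International Congress of Mathematicians (Z\"urich, 1994)}, pages 1017--1023. Birkh\"auser, 1995.

\bibitem{OAI} OpenAI. No bigeodesics in planar first-passage percolation. Preprint, \url{github.com/openai/math}, 2026.

\bibitem{Pre} A.~Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)}, 34:335--343, 1973.

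\bibitem{Wu} L.~Wu. A new modified logarithmic Sobolev inequality for Poisson point processes and several applications. \emph{Probab. Theory Related Fields}, 118:427--438, 2000.

\end{thebibliography}
\end{document}
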